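\documentclass{amsart}
\usepackage{amssymb}

\newcounter{intro}
\renewcommand{\theintro}{\Alph{intro}}
\newtheorem{theo}[intro]{Theorem}
\newtheorem{coro}[intro]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\av}{\operatorname*{Av}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Betti numbers and exceptional eigenvalues]
{On the Betti numbers and the exceptional eigenvalues\\ of closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 58J50, 53C35; Secondary 22E40, 53C21}
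\keywords{Hyperbolic manifolds, spectral gap, harmonic forms, Betti numbers}

\begin{abstract}
We prove that, for $1\le k<(n-1)/4$, the $k$-th Betti number of a closed hyperbolic $n$-manifold is
at most a constant times the number of eigenvalues of the Laplacian on functions below
$2k(n-1-2k)+\varepsilon$. The constant depends only on $n$, $k$ and $\varepsilon$. Hence, in every
dimension $n\ge6$, and unlike for surfaces, an asymptotically optimal spectral gap is impossible
when one of these Betti numbers is unbounded. In large dimensions, a single harmonic $1$-form forces
$\lambda_1\le24\,n\log n$. No arithmeticity is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected hyperbolic manifold of dimension $n$, with sectional curvature $-1$.
We denote by $b_k(M)$ its real Betti numbers and by
$0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ the eigenvalues of its Laplacian on functions, and we put
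$$N_M(\Lambda)=\#\{j\ge0\,:\,\lambda_j<\Lambda\}.$$
The spectrum of the universal cover $\Hyp^n$ starts at $(n-1)^2/4$. Positive eigenvalues of $M$ below
this number are called exceptional. A sequence of manifolds whose volumes tend to infinity is said to
have an \emph{optimal spectral gap} if $\lambda_1\to(n-1)^2/4$.

In dimension two such sequences exist, by the work of W.~Hide and M.~Magee \cite{HM}. There is also
the following relative statement, due to L.~Louder and M.~Magee \cite{LM}. An eigenvalue of a covering
is called new if it has an eigenfunction orthogonal to the functions lifted from the base.

\begin{theo}\label{A}
For every $\varepsilon>0$, a closed orientable hyperbolic surface has coverings of arbitrarily large
degree without new eigenvalues below $\frac14-\varepsilon$.
\end{theo}

The first Betti numbers of these coverings tend to infinity. One would like to know whether
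Theorem~\ref{A}, or its absolute version, persists in higher dimensions. This question is closely tied
to the problem of deciding which groups have strongly convergent permutation representations; see
\cite{Magee}. Its analogue for flat unitary bundles has a positive answer when the fundamental group is
virtually special \cite{MT}.

We show that from dimension six on there is an obstruction, and that it is topological. For
$0\le s<\frac{n-1}2$, let $c(s)$ be the mean value of $\sin^{-2s}(\vartheta/2)$ on the sphere
$S^{n-1}$, where $\vartheta$ is the distance to a fixed point. Then $1\le c(s)<\infty$.

\begin{theo}\label{B}
Let $k\ge1$ be an integer and let $2k<s<\frac{n-1}2$. Every closed hyperbolic $n$-manifold satisfies
$$b_k(M)\le 4\binom nk\bigl(4c(s)\bigr)^{\frac{2k}{s-2k}}\;N_M\bigl(s(n-1-s)\bigr).$$
\end{theo}

Neither the volume nor the injectivity radius enters this inequality. Apart from $\lambda_0$, all the
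eigenvalues counted on the right are exceptional.

\begin{coro}\label{C}
Let $1\le k<\frac{n-1}4$ and let $(M_i)$ be a sequence of closed hyperbolic $n$-manifolds such that
$b_k(M_i)\to\infty$. Then
$$\lambda_1(M_i)\le 2k(n-1-2k)+O\Bigl(\frac1{\log b_k(M_i)}\Bigr),$$
so that the sequence does not have an optimal spectral gap. If the $M_i$ cover a fixed closed manifold,
then for every $\varepsilon>0$ there is $a>0$ such that, for large $i$, at least $a\,b_k(M_i)$ new
eigenvalues of $M_i$ lie below $2k(n-1-2k)+\varepsilon$.
\end{coro}

For $k=1$ the limiting bound is $2n-6$, and it applies to every $n\ge6$. Sequences with
$b_1\to\infty$ exist in all dimensions, both arithmetic \cite{Millson} and non-arithmetic
\cite{Lubotzky}. When the dimension is large, one cohomology class of degree one is already enough.

\begin{theo}\label{D}
There is an integer $n_0$ such that every closed hyperbolic manifold of dimension $n\ge n_0$ with
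$b_1(M)>0$ satisfies
$$\lambda_1(M)\le 24\,n\log n.$$
In particular, if $n$ is large, all but finitely many members of a sequence with an optimal spectral gap
have a finite first homology group.
\end{theo}

Theorem~\ref{B} has a counterpart for every semisimple group. We say that a unitary representation is
spherical if it is irreducible and has a nonzero vector fixed by a maximal compact subgroup $K$.

\begin{theo}\label{E}
Let $G$ be a connected semisimple Lie group with finite centre, and let $\pi$ be an irreducible unitary
representation of $G$. Assume that some $K$-type occurs exactly once in $\pi$, and that the matrix
coefficients of its vectors do not all lie in $L^q(G)$, for some $q>4$. Then there is a constant
$C(\pi)$ with the following property. For every cocompact lattice $\Gamma$, the multiplicity of $\pi$ in
$L^2(\Gamma\backslash G)$ is at most $C(\pi)$ times the total multiplicity of the non-tempered spherical
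representations.
\end{theo}

Let us compare these statements with earlier work. For congruence coverings of arithmetic manifolds of
simplest type, M.~Burger, J.-S.~Li and P.~Sarnak \cite{BLS} showed that the numbers $j(n-1-j)$, for
integers $0\le j<\frac{n-1}2$, belong to the automorphic spectrum. Our threshold is the member $j=2k$ of
their list. M.~Burger and P.~Sarnak \cite{BS} proved that the automorphic spectrum of an arithmetic group
is stable under tensor products. Theorem~\ref{E} is a statement of the same kind about
$\pi\otimes\bar\pi$, for a single arbitrary lattice, and it uses no Hecke operators.

For general manifolds, the domination of heat semigroups \cite{HSU} gives
$b_k\le\binom nk e^{k(n-k)t}\sum_je^{-\lambda_jt}$. The non-exceptional part of this sum is proportional
to the volume, so this inequality only detects exceptional eigenvalues when $b_k$ exceeds a power of the
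volume. J.~Bonifacio, D.~Maz\'a\v c and S.~Pal \cite{BMP} obtained an upper bound for $\lambda_1$ on
hyperbolic $3$-orbifolds with $b_1>0$. They use relations between integrals of products of four
eigentensors, as does \cite{Bonifacio}, and our proof of Theorem~\ref{D} rests on relations of this
type. Theorems~\ref{B} and \ref{E} are proved by taking the entries of the pointwise Gram matrix of a
family of harmonic forms as test functions. A similar squaring of correlations is used for graphs by
B.~Barak, P.~Raghavendra and D.~Steurer \cite{BRS}.

Our results do not settle the existence of optimal spectral gaps in full. They leave open the dimensions
$n\le5$, and the sequences whose Betti numbers of degree less than $\frac{n-1}4$ stay bounded (with
$b_1=0$ if $n$ is large). We do not prove that the threshold $2k(n-1-2k)$ is optimal, and we do not know
whether the logarithm in Theorem~\ref{D} is needed.

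The plan of the paper is the following. Section~2 fixes the notation. Section~3 contains a mean value
inequality for harmonic forms and the properties of Gram matrices that we need. In Section~4 we prove
Theorem~\ref{B}, Corollary~\ref{C} and Theorem~\ref{E}, as well as a variant valid on every closed
Riemannian manifold. Section~5 is devoted to Theorem~\ref{D}.

\section{Notations and preliminaries}

\subsection{Laplacians}

The Laplacian $\Delta$ on functions is nonnegative, and it acts entrywise on matrix valued functions.
Matrices and tensors carry their Hilbert--Schmidt norms, written $|\cdot|$, and $\|\cdot\|$ is an $L^2$
norm. The symbol $\av$ denotes a mean value.

A form is called harmonic if it is closed and coclosed. On a closed manifold, the harmonic $k$-forms
make up a space of dimension $b_k$, and they solve
\begin{equation}\label{weitz}
\nabla^*\nabla\omega+\cR\omega=0,
\end{equation}
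where $\cR$ is the Weitzenb\"ock endomorphism. In curvature $-1$ one has $\cR=-k(n-k)$.

\subsection{Spherical means}

Let $M$ be hyperbolic and let $t>0$. We denote by $A_tf(x)$ the mean value of the lift of $f$ on the
sphere of radius $t$ of $\Hyp^n$ centred at a lift of $x$. The geodesic flow preserves the Liouville
measure. Hence
\begin{equation}\label{nut}
\int_M f_1\,A_tf_2=\int_{M\times M}f_1(x)f_2(y)\,d\nu_t(x,y)
\end{equation}
for a measure $\nu_t$ whose two marginals are the Riemannian measure.

If $\Delta f=\lambda f$ with $\lambda=\sigma(n-1-\sigma)$, then $A_tf=\varphi_\lambda(t)f$, where
$$\varphi_\lambda(t)=\av_{S^{n-1}}\bigl(e^t\sin^2(\vartheta/2)+e^{-t}\cos^2(\vartheta/2)\bigr)^{-\sigma}$$
is the spherical function (see \cite{Helgason}, Chapter~IV). For $\lambda\ge0$ we may take either
$\sigma\in[0,\frac{n-1}2]$ or $\operatorname{Re}\sigma=\frac{n-1}2$.

\begin{lem}\label{sph}
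If $0\le s<\frac{n-1}2$ and $\lambda\ge s(n-1-s)$, then $|\varphi_\lambda(t)|\le c(s)e^{-st}$.
\end{lem}

\begin{proof}
The modulus of the above mean value is at most its value at $\operatorname{Re}\sigma$. As a function
of a real $\sigma$, the mean value is convex and invariant under $\sigma\mapsto n-1-\sigma$. It is
therefore nonincreasing on $[0,\frac{n-1}2]$, and it suffices to consider $\sigma=s$. In that case we
discard the term $e^{-t}\cos^2(\vartheta/2)$.
\end{proof}

\section{The Gram matrix associated with a family of harmonic forms}

\subsection{A mean value inequality}

The next proposition says that a harmonic $k$-form cannot decay faster than $e^{-kt}$ on average.

\begin{prop}\label{mean}
Let $1\le k\le n-1$ and let $\omega$ be a harmonic $k$-form on $\Hyp^n$ with values in a finite
dimensional Euclidean space. For every point $x$ and every $t>0$,
$$\av_{d(x,y)=t}|\omega(y)|\ge\Bigl(1-\frac kn\Bigr)\frac{|\omega(x)|}{\cosh^kt}.$$
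\end{prop}

\begin{proof}
We may assume that $\xi=\omega(x)$ is nonzero. In polar coordinates at $x$, the metric is
$dt^2+\sinh^2t\,g_S$, where $S$ is the unit sphere of $T_x\Hyp^n$. Write
$\omega=\alpha(t)+dt\wedge\beta(t)$, where $\alpha(t)$ and $\beta(t)$ are forms on $S$ of degrees $k$
and $k-1$. Since $\omega$ is closed and coclosed,
\begin{equation}\label{polar}
\alpha'=d_S\beta,\qquad
\bigl(\sinh^{n-2k+1}t\;\beta\bigr)'=\sinh^{n-2k-1}t\;d_S^*\alpha.
\end{equation}
The second equation expresses that $\omega$ is orthogonal to $d(\chi(t)\zeta)$ for all compactly
supported functions $\chi$ and all $(k-1)$-forms $\zeta$ on $S$.

Regard $\xi$ as a constant form on $T_x\Hyp^n$. Let $\xi_S$ be its restriction to $S$, and let $\zeta$
be the restriction of $\frac1k\iota_\nu\xi$, where $\nu$ is the position vector. In Euclidean polar
coordinates, $\xi=t^k\xi_S+dt\wedge kt^{k-1}\zeta$. The Euclidean version of \eqref{polar}, in which
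$\sinh t$ is replaced by $t$, thus gives
$$d_S\zeta=\xi_S,\qquad d_S^*\xi_S=k(n-k)\zeta.$$

Put $f(t)=\av_S\langle\alpha(t),\xi_S\rangle$ and $p(t)=\sinh^{n-2k+1}t$. By \eqref{polar} we have
$f'=k(n-k)\av_S\langle\beta,\zeta\rangle$ and
$$(pf')'=k(n-k)\sinh^{n-2k-1}t\;f.$$
As $t\to0$, we have $f'(t)=O(t^{k-1})$ and $f(t)\sim f_0t^k$, where
$$f_0=\av_S|\xi_S|^2=\Bigl(1-\frac kn\Bigr)|\xi|^2.$$

The function $h=\tanh^kt$ satisfies $ph'=k\sinh^{n-k}t\cosh^{-k-1}t$, whence
$$(ph')'=k(n-k)\sinh^{n-2k-1}t\;h-k(k+1)\frac{\sinh^{n-k+1}t}{\cosh^{k+2}t}.$$
The Wronskian $W=p(f'h-fh')$ tends to $0$ at $t=0$, and $W'$ is a positive multiple of $f$. As long as
$f$ is positive, $W$ is therefore nonnegative and $f/h$ is nondecreasing. It follows that
$f\ge f_0\tanh^kt$ for all $t>0$.

Finally, $|\xi_S|\le|\xi|$ and $|\omega|\ge|\alpha|_{g_S}/\sinh^kt$. So the mean value of $|\omega|$ is
at least $f(t)/(|\xi|\sinh^kt)$, which gives the result.
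\end{proof}

\subsection{The normalized Gram matrix}

Let $X$ be a closed manifold with a volume density, and let $\omega_1,\dots,\omega_b$ be continuous
sections of a Euclidean or Hermitian bundle of rank $r$ over $X$. We assume that they are orthonormal in
$L^2$, and we define
$$\Theta(x)=\bigl(\langle\omega_i(x),\omega_j(x)\rangle\bigr)_{i,j},\qquad
\theta=|\Theta|,\qquad
\cK(x,y)=\sum_i\overline{\omega_i(x)}\otimes\omega_i(y).$$
Expanding the square, we get
\begin{equation}\label{gram}
|\cK(x,y)|^2=\langle\Theta(x),\Theta(y)\rangle,\qquad|\cK(x,x)|=\theta(x).
\end{equation}
The matrix $\Theta(x)$ is positive semidefinite and has rank at most $r$. Hence
\begin{equation}\label{rank}
\theta\le\tr\Theta\le\sqrt r\,\theta,\qquad\int_X\theta\ge\frac b{\sqrt r}.
\end{equation}

Our test function is the matrix valued function
$$\Xi=\theta^{-1/2}\Theta,$$
extended by $0$ where $\theta$ vanishes. It satisfies $\|\Xi\|^2=\int_X\theta$. The normalization by
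$\theta^{-1/2}$ is what makes the next lemma uniform when the sections concentrate on a small part of
$X$.

\begin{lem}\label{capture}
Let $\psi\ge0$ be a measurable function such that $\psi^2\theta\le1$. For every function $\phi$ with
$\|\phi\|=1$,
$$\Bigl|\int_X\phi\,\psi\,\Theta\Bigr|^2\le\sqrt r.$$
In particular, $|\int_X\phi\,\Xi|^2\le\frac rb\|\Xi\|^2$.
\end{lem}

\begin{proof}
The entry $(i,j)$ of the integral is the $L^2$ scalar product of $\phi\psi\omega_i$ with $\omega_j$. By
Bessel's inequality and \eqref{rank}, the left-hand side is at most
$$\sum_i\|\phi\psi\omega_i\|^2=\int_X|\phi|^2\psi^2\tr\Theta\le\sqrt r.$$
For the last assertion, take $\psi=\theta^{-1/2}$ and use $\|\Xi\|^2\ge b/\sqrt r$.
\end{proof}

\begin{lem}\label{square}
Let $\nu$ be a measure on $X\times X$ whose two marginals are the volume measure, and let $\gamma\ge0$.
If $\int|\cK|\,d\nu\ge\gamma\int_X\theta$, then
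$$\int\langle\Xi(x),\Xi(y)\rangle\,d\nu(x,y)\ge\gamma^2\|\Xi\|^2.$$
\end{lem}

\begin{proof}
By \eqref{gram},
$|\cK(x,y)|^2=\langle\Xi(x),\Xi(y)\rangle\sqrt{\theta(x)\theta(y)}$. Two applications of the
Cauchy--Schwarz inequality give
\begin{align*}
\Bigl(\int|\cK|\,d\nu\Bigr)^2
&\le\int\langle\Xi(x),\Xi(y)\rangle\,d\nu\cdot\int\sqrt{\theta(x)\theta(y)}\,d\nu\\
&\le\int\langle\Xi(x),\Xi(y)\rangle\,d\nu\cdot\int_X\theta.\qedhere
\end{align*}
\end{proof}

\section{The small eigenvalues of manifolds with large Betti numbers}

\subsection{Spectral results}

Theorem~\ref{B} will follow from an inequality which holds in every degree.

\begin{thm}\label{main}
Let $M$ be a closed hyperbolic $n$-manifold and let $1\le k\le n-1$ be such that $b_k(M)>0$. For all
$t>0$ and $\Lambda>0$,
$$\frac{(1-k/n)^2}{\cosh^{2k}t}\le\binom nk\frac{N_M(\Lambda)}{b_k(M)}
+\sup_{\lambda\ge\Lambda}|\varphi_\lambda(t)|.$$
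\end{thm}

\begin{proof}
Apply the constructions of Section~3.2 to an orthonormal basis of harmonic $k$-forms, so that
$b=b_k(M)$ and $r=\binom nk$. For fixed $x$, the map $y\mapsto\cK(x,y)$ is a harmonic $k$-form with
values in $\wedge^kT_x^*M$, whose norm at $y=x$ is $\theta(x)$. We lift it to $\Hyp^n$, apply
Proposition~\ref{mean}, and integrate over $x$. This gives
$$\int|\cK|\,d\nu_t\ge\frac{1-k/n}{\cosh^kt}\int_M\theta.$$
By Lemma~\ref{square} and \eqref{nut},
\begin{equation}\label{lower}
\int_M\langle A_t\Xi,\Xi\rangle\ge\frac{(1-k/n)^2}{\cosh^{2k}t}\|\Xi\|^2.
\end{equation}

Let $(\phi_j)$ be an orthonormal basis of real eigenfunctions, and put $\Xi_j=\int_M\phi_j\Xi$. The
left-hand side of \eqref{lower} equals $\sum_j\varphi_{\lambda_j}(t)|\Xi_j|^2$. Since
$|\varphi_{\lambda_j}|\le1$, Lemma~\ref{capture} shows that each term with $\lambda_j<\Lambda$ is at most
$\frac rb\|\Xi\|^2$. The sum of the other terms is at most
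$\sup_{\lambda\ge\Lambda}|\varphi_\lambda(t)|\,\|\Xi\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
We may assume that $b_k(M)>0$. Take $\Lambda=s(n-1-s)$. As $k<n/4$, we have $(1-k/n)^2\ge\frac12$.
Theorem~\ref{main} and Lemma~\ref{sph} yield
$$\frac12e^{-2kt}\le\binom nk\frac{N_M(\Lambda)}{b_k(M)}+c(s)e^{-st}.$$
Define $t>0$ by $e^{(s-2k)t}=4c(s)$. The last term is then $\frac14e^{-2kt}$, and we obtain
$b_k(M)\le4\binom nke^{2kt}N_M(\Lambda)$. This is the stated inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Fix $s_0$ with $2k<s_0<\frac{n-1}2$. The function $c$ is increasing. If $2k<s\le s_0$ and
$\lambda_1(M_i)\ge s(n-1-s)$, then $N_{M_i}(s(n-1-s))=1$, and Theorem~\ref{B} gives
$$b_k(M_i)\le4\binom nk\bigl(4c(s_0)\bigr)^{\frac{2k}{s-2k}}.$$
This fails for $s=2k+C/\log b_k(M_i)$ when $i$ is large, if $C=C(n,k)$ is large enough. The first
assertion follows. Note that $2k(n-1-2k)<(n-1)^2/4$.

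For the second one, fix $s\in(2k,s_0]$ such that $s(n-1-s)\le2k(n-1-2k)+\varepsilon$. Then
$N_{M_i}(s(n-1-s))$ is at least a constant times $b_k(M_i)$, and only a bounded number of these
eigenvalues come from the base.
\end{proof}

\subsection{Comparison with the Bochner method}

Letting spheres shrink to points, one is led to estimate the Rayleigh quotient of $\Xi$. The resulting
threshold is less good, but the constants are simple and no symmetry is required.

\begin{thm}\label{bochner}
Let $M$ be a closed Riemannian $n$-manifold whose Weitzenb\"ock endomorphism on $k$-forms satisfies
$\cR\ge-\kappa$, with $\kappa\ge0$. For every $\Lambda>0$,
$$\Bigl(1-\frac{2\kappa}\Lambda\Bigr)b_k(M)\le\binom nkN_M(\Lambda).$$
\end{thm}

\begin{proof}
We may assume that $b=b_k(M)>0$, and we keep the notation of the proof of Theorem~\ref{main}. View
$P(x)=\cK(x,x)$ as a symmetric endomorphism of $\wedge^kT_x^*M$, so that $|P|=\theta$. Put
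$$Q=\sum_{i,j}\Theta_{ij}\langle\nabla\omega_i,\nabla\omega_j\rangle
=\Bigl|\sum_i\nabla\omega_i\otimes\omega_i\Bigr|^2.$$
Then $|\nabla P|^2\le4Q$. By \eqref{weitz},
$\Delta\Theta_{ij}=-2\langle\cR\omega_i,\omega_j\rangle-2\langle\nabla\omega_i,\nabla\omega_j\rangle$,
and therefore
$$\langle\Delta\Theta,\Theta\rangle=-2\tr(\cR P^2)-2Q\le2\kappa\theta^2-\tfrac12|\nabla P|^2.$$

For $\varepsilon>0$, let $u=(\theta^2+\varepsilon)^{1/2}$. We have $|du|\le|\nabla P|$ and
$$u\Delta u-|du|^2=\tfrac12\Delta\theta^2=\langle\Delta\Theta,\Theta\rangle-|d\Theta|^2.$$
Hence
$$|d\Theta|^2-\tfrac12|du|^2\le2\kappa\theta^2-u\Delta u.$$
Set $\Xi_\varepsilon=u^{-1/2}\Theta$. Since $\langle d\Theta,\Theta\rangle=u\,du$ and $\theta\le u$,
$$|d\Xi_\varepsilon|^2\le\frac{|d\Theta|^2-\frac34|du|^2}u\le2\kappa|\Xi_\varepsilon|^2-\Delta u.$$
Integrating, we find $\|d\Xi_\varepsilon\|^2\le2\kappa\|\Xi_\varepsilon\|^2$.

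The projection of $\Xi_\varepsilon$ on the eigenfunctions with $\lambda_j<\Lambda$ thus has squared norm
at least $(1-2\kappa/\Lambda)\|\Xi_\varepsilon\|^2$. By Lemma~\ref{capture}, this squared norm is at most
$\sqrt r\,N_M(\Lambda)$. As $\varepsilon\to0$, $\|\Xi_\varepsilon\|^2$ tends to $\int\theta\ge b/\sqrt r$,
and the theorem follows.
\end{proof}

For $\kappa=0$ and small $\Lambda$, this is Bochner's bound $b_k\le\binom nk$. On a hyperbolic manifold
we may take $\kappa=k(n-k)$. The threshold $2k(n-k)$ then exceeds that of Theorem~\ref{B} by $2k(k+1)$.

\begin{cor}
\begin{enumerate}
\item If $M$ is a closed hyperbolic $n$-manifold with $b_k>\binom nk$, then
$$\lambda_1(M)\le\frac{2k(n-k)\,b_k}{b_k-\binom nk}.$$
\item If $M$ is a closed complex hyperbolic manifold of complex dimension $n$, with sectional curvature
in $[-4,-1]$, and if $1\le k\le n$, then
$$b_k(M)\le2\binom{2n}kN_M\bigl(8k(n+1)\bigr).$$
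\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $\Lambda=\lambda_1$. For (2), we use the bound $\cR\ge-2k(n+1)$, which is proved for
$k\le n$ by G.~Carron and E.~Pedon (\cite{CP}, Section~4.2), and we take $\Lambda=4\kappa$.
\end{proof}

The spectrum of complex hyperbolic space starts at $n^2$. So the positive eigenvalues counted in (2) are
exceptional as soon as $8k(n+1)\le n^2$.

\subsection{The case of general locally symmetric spaces}

\begin{proof}[Proof of Theorem~\ref{E}]
Let $V_\tau$ be the $K$-type of the statement and let $v_1,\dots,v_r$ be an orthonormal basis of it.
Denote by $\Psi(g)$ the matrix $(\langle\pi(g)v_a,v_c\rangle)_{a,c}$. Let $b>0$ be the multiplicity of
$\pi$, and choose isometric intertwining maps $\iota_1,\dots,\iota_b$ from $\pi$ to
$L^2(\Gamma\backslash G)$ with orthogonal ranges. They send smooth vectors to smooth functions. The
functions
$$\omega_i=r^{-1/2}(\iota_iv_1,\dots,\iota_iv_r):\Gamma\backslash G\to\C^r$$
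are orthonormal. The associated matrices $\Theta$ and $\Xi$ are right $K$-invariant.

Fix $x\in\Gamma\backslash G$ and consider, on smooth vectors, the Hermitian form
$$q(v,v')=\sum_i\iota_iv(x)\,\overline{\iota_iv'(x)}.$$
Its average $\bar q$ under $K$ is $K$-invariant. As $V_\tau$ occurs only once in $\pi$, Schur's lemma
gives
$$\bar q(v,v')=\tr\Theta(x)\,\langle v,v'\rangle\qquad\text{for all smooth $v$ and all }v'\in V_\tau.$$
For $k\in K$, the vectors $\pi(k)v_c$ form an orthonormal basis of $V_\tau$. So $r|\cK(x,xkg)|$ is the
norm of the matrix with entries $q(\pi(kg)v_a,\pi(k)v_c)$. The average of this matrix over $k$ is
$\tr\Theta(x)\,\Psi(g)$. By the triangle inequality and \eqref{rank},
$$\int_K|\cK(x,xkg)|\,dk\ge\gamma\,\theta(x),\qquad\text{where }\gamma=\frac{|\Psi(g)|}r.$$

Let $A_gf(x)=\int_Kf(xkg)\,dk$. Lemma~\ref{square}, applied to the image of $dx\,dk$ under
$(x,k)\mapsto(x,xkg)$, gives
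$$\int\langle A_g\Xi,\Xi\rangle\ge\gamma^2\|\Xi\|^2.$$
The space $L^2(\Gamma\backslash G)^K$ has an orthonormal basis consisting of $K$-fixed vectors of
spherical subrepresentations $\sigma$. On such a vector, $A_g$ acts by the spherical function
$\varphi_\sigma(g)$, which has modulus at most $1$. Let $N$ be the number of basis vectors for which
$|\varphi_\sigma(g)|>\gamma^2/2$. Lemma~\ref{capture} yields $\gamma^2\le rN/b+\gamma^2/2$. Thus, if
$\gamma>0$,
\begin{equation}\label{mult}
b\le2r\gamma^{-2}N.
\end{equation}

It remains to choose $g$. Let $\varphi_0$ be the Harish-Chandra function of $G$. It is positive, it lies
in $L^{2+\varepsilon}(G)$ for all $\varepsilon>0$, and $|\varphi_\sigma|\le\varphi_0$ for every tempered
spherical $\sigma$ (see \cite{CHH}). If we had $|\Psi|^2\le2r^2\varphi_0$ on all of $G$, then $\Psi$
would lie in $L^q(G)$ for every $q>4$. So there is $g$, depending only on $\pi$, such that
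$\gamma^2/2>\varphi_0(g)$. For this $g$, every representation counted by $N$ is non-tempered, and
\eqref{mult} proves the theorem.
\end{proof}

\section{On hyperbolic manifolds with positive first Betti number}

When $b_1\le n$, the rank inequality \eqref{rank} does not prevent the Gram matrix from being constant,
and another argument is needed. We first show that a large spectral gap forces a harmonic $1$-form to
have almost constant length. We then show that this is incompatible with the curvature.

In this section $n\ge5$, $\E$ is the mean value on $M$, and $\|f\|^2=\E|f|^2$. We fix a harmonic
$1$-form $\omega$, identified with a vector field, and we normalize it so that
$$F=|\omega|^2\qquad\text{satisfies}\qquad\E F=1.$$

\subsection{Higher derivatives of a harmonic $1$-form}

Let $\cH_j$ be the $O(n)$-module of trace-free symmetric tensors of degree $j$. For $j\ge1$, let $T_j$
be the $\cH_j$-component of $\nabla^{j-1}\omega$, and put
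$$G_j=|T_j|^2,\qquad g_j=\E G_j,\qquad c_j=j(n+j-2).$$
Thus $G_1=F$. We also set $G_0=0$ and $g_0=0$.

\begin{lem}\label{rec}
We have $\nabla^*\nabla T_j=c_jT_j$. There are constants $d_j\ge0$, with $d_1=0$, such that
\begin{equation}\label{three}
G_{j+1}=\bigl(c_j-\tfrac12\Delta\bigr)G_j-d_jG_{j-1}.
\end{equation}
Moreover $0<g_{j+1}\le c_jg_j$ for $j\ge1$, and $d_j\le c_jc_{j-1}$ for $j\ge2$.
\end{lem}

\begin{proof}
On a locally symmetric space, the Lichnerowicz Laplacian commutes with $\nabla$ and with the projections
onto the $O(n)$-components of tensors \cite{Lich}. It annihilates $\omega$, and in curvature $-1$ it
equals $\nabla^*\nabla-c_j$ on $\cH_j$. This gives the first assertion, and hence
\begin{equation}\label{bochT}
\tfrac12\Delta G_j=c_jG_j-|\nabla T_j|^2.
\end{equation}

Locally $\omega=du$ with $u$ harmonic. In normal coordinates at $x$, the first nonzero term of positive
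degree $i$ in the Taylor expansion of $u$ is a harmonic polynomial, proportional to $T_i(x)$. So the
$(j+1)$-jet of $u$ at $x$, modulo constants, is determined by $T_1(x),\dots,T_{j+1}(x)$. Consequently
$\nabla T_j(x)$ is an $O(n)$-equivariant linear function of these tensors.

Now $\R^n\otimes\cH_j$ is the orthogonal sum of $\cH_{j+1}$, of $\cH_{j-1}$, and of an irreducible module
isomorphic to none of the $\cH_i$. The first component of $\nabla T_j$ is $T_{j+1}$. By Schur's lemma,
the second one is a multiple of $T_{j-1}$ (and vanishes if $j=1$), and the third one vanishes. Thus
$|\nabla T_j|^2=G_{j+1}+d_jG_{j-1}$, which proves \eqref{three}.

If $T_{j+1}$ vanished identically, $T_j$ would be a trace-free conformal Killing tensor. On a closed
manifold of negative sectional curvature, every such tensor of positive degree is zero \cite{DS}. By
induction, all the $g_j$ with $j\ge1$ are positive. Integrating \eqref{three} gives
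$g_{j+1}=c_jg_j-d_jg_{j-1}$. Hence $g_{j+1}\le c_jg_j$ and, for $j\ge2$,
$d_jg_{j-1}\le c_jg_j\le c_jc_{j-1}g_{j-1}$.
\end{proof}

\begin{prop}\label{const}
Let $J\ge3$ and assume that $\lambda_1\ge8c_J$. Then
$$\|G_j\|\le\sqrt2\,g_j\quad(1\le j\le J),\qquad\|\Delta F\|\le16\,c_J\,2^{-J}.$$
\end{prop}

\begin{proof}
We multiply \eqref{bochT} by $G_j$, integrate, and use $|dG_j|^2\le4G_j|\nabla T_j|^2$. This gives
$\|dG_j\|^2\le\frac43c_j\|G_j\|^2$. For $j\le J$ it follows that $\|G_j-g_j\|^2\le\frac16\|G_j\|^2$, so
that
\begin{equation}\label{var}
\|G_j-g_j\|\le g_j.
\end{equation}
The first assertion follows.

By \eqref{three}, $G_j=p_j(\Delta)F$, where $p_0=0$, $p_1=1$ and
$$p_{j+1}(\lambda)=\bigl(c_j-\tfrac\lambda2\bigr)p_j(\lambda)-d_jp_{j-1}(\lambda).$$
Let $\lambda\ge8c_J$. We claim that $|p_{j+1}(\lambda)|\ge\frac\lambda4|p_j(\lambda)|$ for $1\le j<J$.
Indeed $c_j\le\lambda/8$ and $d_j\le\lambda^2/64$, so by induction
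$$|p_{j+1}(\lambda)|\ge\Bigl(\frac\lambda2-\frac\lambda8-\frac\lambda{16}\Bigr)|p_j(\lambda)|.$$
Therefore $|p_J(\lambda)|\ge\frac\lambda4(2c_J)^{J-2}$ for every positive eigenvalue $\lambda$. With
\eqref{var} and Lemma~\ref{rec}, we obtain
$$\tfrac14(2c_J)^{J-2}\|\Delta F\|\le\|G_J-g_J\|\le g_J\le c_J^{J-1}.\qedhere$$
\end{proof}

\subsection{Two curvature identities}

Write $H=T_2=\nabla\omega$ and $T=T_3$. We regard symmetric $2$-tensors as matrices in an orthonormal
frame $(e_l)$, and we write $v\odot w=v\otimes w+w\otimes v$. Let $T^{(l)}$ be the matrix
$(T_{ijl})_{i,j}$. Note that $dF=2H\omega$. In curvature $-1$, the Ricci identity reads
\begin{equation}\label{ricci}
\nabla_lH_{ij}-\nabla_iH_{lj}=\omega_l\delta_{ij}-\omega_i\delta_{lj}.
\end{equation}
It implies that
\begin{equation}\label{TL}
\nabla_lH=T^{(l)}+L_l,\qquad L_l=\frac2{n+2}\,\omega_lI-\frac n{n+2}\,e_l\odot\omega.
\end{equation}
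Indeed, $L$ is trace-free in $i,j$ and also satisfies \eqref{ricci}, so that $\nabla H-L$ is totally
symmetric and trace-free; and $L$ is orthogonal to all such tensors. A direct computation gives
$|L|^2=\frac{2n(n-1)}{n+2}F\le2nF$. Since $g_2=n-1$ and $\|\nabla H\|^2=2ng_2$, we get
\begin{equation}\label{g3}
2n(n-2)\le g_3\le2n^2.
\end{equation}

We introduce the tensor
$$B=H^2-FI+\omega\otimes\omega.$$
The first identity shows that $B$ is small when $F$ is almost constant.

\begin{lem}\label{Bsmall}
We have
$$\|B\|^2+\|\nabla_\omega H\|^2=\tfrac14\|\Delta F\|^2+\tfrac{n+3}4\|dF\|^2.$$
\end{lem}

\begin{proof}
Differentiating $dF=2H\omega$ and using \eqref{ricci}, we find
$$\tfrac12\Hess F=\nabla_\omega H+B.$$
As $H$ is trace-free,
$$\langle\nabla_\omega H,B\rangle=\nabla_\omega\bigl(\tfrac13\tr H^3+H(\omega,\omega)\bigr)-2|H\omega|^2.$$
The vector field $\omega$ is divergence free, so the mean value of this expression is
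$-\frac12\|dF\|^2$. Hence
$$\tfrac14\|\Hess F\|^2=\|\nabla_\omega H\|^2+\|B\|^2-\|dF\|^2.$$
We conclude with Bochner's formula $\|\Hess F\|^2=\|\Delta F\|^2+(n-1)\|dF\|^2$.
\end{proof}

The second one will show that $\nabla B$ is large.

\begin{lem}\label{alg}
At every point,
$$\sum_l|T^{(l)}H+HT^{(l)}|^2\ge FG_3-|T(\omega,\cdot,\cdot)|^2-|B|\,G_3.$$
\end{lem}

\begin{proof}
Choose a frame in which $H$ is diagonal, with eigenvalues $h_i$. The left-hand side is
$\sum_{i,j,l}(h_i+h_j)^2T_{ijl}^2$. We have
$$(h_i+h_j)^2+(h_j+h_l)^2+(h_l+h_i)^2=h_i^2+h_j^2+h_l^2+(h_i+h_j+h_l)^2.$$
Since $T$ is totally symmetric, the left-hand side is thus at least
$$\sum_{i,j,l}h_i^2T_{ijl}^2=\langle H^2,Y\rangle,\qquad\text{where }Y=\sum_l(T^{(l)})^2.$$
The matrix $Y$ is positive semidefinite with trace $G_3$, so $|Y|\le G_3$. Moreover
$Y(\omega,\omega)=|T(\omega,\cdot,\cdot)|^2$. It remains to substitute $H^2=FI-\omega\otimes\omega+B$.
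\end{proof}

\subsection{Proof of Theorem~\ref{D}}

Let $J=\lceil2\log_2n\rceil$. Then $8c_J=(16/\log2+o(1))\,n\log n$, which is less than $24\,n\log n$ for
large $n$. We assume that $\lambda_1\ge8c_J$ and look for a contradiction. All the estimates below are
uniform in $M$ and $\omega$ as $n\to\infty$.

By Proposition~\ref{const} and \eqref{g3},
\begin{equation}\label{sizes}
\|F\|=O(1),\quad\|G_2\|=O(n),\quad\|G_3\|=O(n^2),\quad
\eta:=\|\Delta F\|=O\Bigl(\frac{\log n}n\Bigr).
\end{equation}
We also have $\|F-1\|\le\eta/\lambda_1$ and $\|dF\|^2\le\eta^2/\lambda_1$. Since $\lambda_1\ge8n$,
Lemma~\ref{Bsmall} gives
\begin{equation}\label{small}
\|B\|\le\eta,\qquad\|\nabla_\omega H\|\le\eta.
\end{equation}

Let us first bound $\|\nabla B\|$ from above. Using $\nabla^*\nabla H=2nH$ and
$\nabla^*\nabla\omega=(n-1)\omega$, we compute
$$\nabla^*\nabla B=(4n-2)H^2-2\sum_l(\nabla_lH)^2-(\Delta F)I+2(n-1)\,\omega\otimes\omega.$$
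Here $|H^2|\le G_2$ and $|\sum_l(\nabla_lH)^2|\le|\nabla H|^2\le G_3+2nF$. So
$\|\nabla^*\nabla B\|=O(n^2)$ by \eqref{sizes}, and
\begin{equation}\label{upperB}
\|\nabla B\|^2\le\|B\|\,\|\nabla^*\nabla B\|=o(n^2).
\end{equation}

We now bound the same quantity from below. By \eqref{TL},
$$\nabla_lB=T^{(l)}H+HT^{(l)}+Z_l,\qquad
Z_l=L_lH+HL_l-(\partial_lF)I+(He_l)\odot\omega.$$
Since
$$L_lH=\frac2{n+2}\,\omega_lH-\frac n{n+2}\bigl(e_l\otimes H\omega+\omega\otimes He_l\bigr),$$
the sum $\sum_l|Z_l|^2$ is at most an absolute constant times $FG_2+n|dF|^2$. Its mean value is
therefore $O(n)$.

By \eqref{TL} again,
$$T(\omega,\cdot,\cdot)=\nabla_\omega H-\frac2{n+2}FI+\frac{2n}{n+2}\,\omega\otimes\omega,$$
and this tensor has $L^2$ norm $O(1)$ by \eqref{sizes} and \eqref{small}. Integrating the inequality of
Lemma~\ref{alg} and using \eqref{g3}, we get
\begin{align*}
\E\sum_l|T^{(l)}H+HT^{(l)}|^2
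&\ge g_3-\bigl(\|F-1\|+\|B\|\bigr)\|G_3\|-O(1)\\
&\ge(2-o(1))\,n^2.
\end{align*}
Hence $\|\nabla B\|\ge(\sqrt2-o(1))\,n$. For large $n$ this contradicts \eqref{upperB}, which proves the
bound on $\lambda_1$.

The last assertion of the theorem follows, because $24\,n\log n<(n-1)^2/4$ for large $n$. \qed

\end{document}
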